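\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\kk}{{\bf k}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\f}{\mathfrak f}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\dmr}{\mathfrak{dmr}}
\newcommand{\krv}{\mathfrak{krv}}
\newcommand{\SL}{\mathfrak{sl}}
\newcommand{\TT}{{\bf T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\DMR}{\operatorname{DMR}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\title[$\Gamma$-functions and double shuffle]{Zagier's formula and $\Gamma$-functions for solutions of the double shuffle equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

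\begin{abstract}
We prove that the Drinfeld generators span the block degree one part of the double shuffle Lie algebra and of the Kashiwara--Vergne Lie algebra. We deduce that Zagier's formula for $\zeta(2,\ldots,2,3,2,\ldots,2)$ is a consequence of the regularized double shuffle relations. We also show that these relations imply $\Gamma$-function formulas for the connection coefficients of rigid Fuchsian systems of any rank with three singular points.
\end{abstract}

\maketitle

\section*{Introduction and main results}

\subsection{Results on $\dmr_0(\kk)$ and $\krv_2(\kk)$}

Throughout, $\kk$ is a field of characteristic $0$, $F_2=\kk\langle A,B\rangle$, and $\f_2\subset F_2$ is the free Lie algebra on $A,B$. The coefficient of a word $w$ in $f\in F_2$ is $(f|w)$, and we write $f=(f|1)+f_AA+f_BB$. For $\psi\in\f_2$, let $\delta_\psi$ be the derivation $A\mapsto[\psi,A]$, $B\mapsto0$, and put $s_\psi(f)=f\psi+\delta_\psi(f)$. The Ihara bracket of $\psi,\psi'$ is $s_\psi(\psi')-s_{\psi'}(\psi)$. If $\psi$ has degree $n$, we put
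$$c(\psi)=(\psi|A^{n-1}B).$$

The algebra $W=\kk\oplus F_2B$ is free on the $y_m=-A^{m-1}B$, $m\geq1$. Its harmonic coproduct is $\Delta_*(y_m)=\sum_{i+j=m}y_i\otimes y_j$, where $y_0=1$. We consider two graded Lie subalgebras of $\f_2$ for the Ihara bracket, in degrees $n\geq3$.

The double shuffle Lie algebra $\dmr_0(\kk)$ of \cite{Ra} consists in degree $n$ of the $\psi$ such that $\psi_BB+c(\psi)B^n/n$ is primitive for $\Delta_*$.

The Kashiwara--Vergne Lie algebra $\krv_2(\kk)$ of \cite{AT} consists in degree $n$ of the $\psi=\psi_2-\psi_1$, where $\psi_1,\psi_2\in\f_2$ satisfy
\begin{equation}\label{KV}
[A,\psi_1]+[B,\psi_2]=0,\qquad
\tr\big((\psi_1)_AA+(\psi_2)_BB\big)=\kappa\tr\big((A+B)^n-A^n-B^n\big)
\end{equation}
for some $\kappa\in\kk$. Here $\tr$ is the projection to cyclic words. The coefficient of $\tr(A^{n-1}B)$ gives $n\kappa=c(\psi)$.

There are inclusions $\grt_1(\kk)\subset\dmr_0(\kk)\subset\krv_2(\kk)$; see \cite{Fu} for the first one, and \cite{Re} for the second one, which we will not use. The smallest of these Lie algebras is now known: it is free on Drinfeld generators $\sigma_3,\sigma_5,\ldots$, with $c(\sigma_n)\neq0$ (\cite{Br,OAI}, see also \cite{W2}). Both inclusions are conjectured to be equalities. We do not prove these conjectures. We prove that they hold in block degree one.

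The {\em block degree} of a word $w$ is the number of pairs of equal consecutive letters in $BwA$. Enriquez proved in \cite{En} that if $\psi\in\grt_1(\kk)$ and $c(\psi)=0$, then $\psi_B$ vanishes on commuting variables. Our main result passes from scalars to traceless $2\times2$ matrices, and does not assume the pentagon equation.

\begin{theorem}\label{main}
Let $\psi$ be a homogeneous element of $\dmr_0(\kk)$ or of $\krv_2(\kk)$, of degree $n\geq3$, with $c(\psi)=0$.

{\rm(a)} For all $a,b\in\SL_2(\kk)$, one has $\psi(a,b)=0$ and $\psi_B(a,b)=0$.

{\rm(b)} One has $(\psi|w)=0$ for every word $w$ of block degree $\leq1$.
\end{theorem}

So in each odd degree $n$, the block degree one parts of all elements of $\dmr_0(\kk)$ and $\krv_2(\kk)$ are proportional to that of $\sigma_n$.

\begin{corollary}\label{free}
For each odd $n\geq3$, let $\psi_n$ be any element of degree $n$ of $\dmr_0(\kk)$ or $\krv_2(\kk)$ with $c(\psi_n)\neq0$. Then the $\psi_n$ generate a free Lie algebra for the Ihara bracket.
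\end{corollary}

This is due to Brown \cite{Br} for motivic elements, and to Willwacher \cite{W1} for arbitrary elements of $\grt_1(\kk)$.

\subsection{$\Gamma$-functions for solutions of the double shuffle equations}

Let $\Phi\in\kk\langle\langle A,B\rangle\rangle$ be group-like, with no terms of degree $1$. Define $\zeta_\Phi(k_1,\ldots,k_d)$ as the coefficient of $y_{k_1}\cdots y_{k_d}$ in $1+\Phi_BB$, and put
$$\Gamma_\Phi(u)=\exp\Big(-\sum_{n\geq2}\zeta_\Phi(n)\frac{u^n}{n}\Big),\qquad
\Phi_*=\Gamma_\Phi(B)(1+\Phi_BB).$$
We write $\Phi\in\DMR(\kk)$ if $\Delta_*(\Phi_*)=\Phi_*\otimes\Phi_*$. This says that the $\zeta_\Phi$ satisfy the regularized double shuffle relations. For the KZ associator and $k_1\geq2$, one has $\zeta_\Phi(k_1,\ldots,k_d)=\sum_{n_1>\cdots>n_d>0}n_1^{-k_1}\cdots n_d^{-k_d}$.

\begin{corollary}\label{zagier}
Let $\Phi\in\DMR(\kk)$.

{\rm(a)} For $a,b\in\SL_2(\kk)$, the series $\Phi_B(ha,hb)\in M_2(\kk)[[h]]$ depends on $\Phi$ only through $\Gamma_\Phi$.

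{\rm(b)} For $i,j\geq0$, both $\zeta_\Phi(\{2\}^j,3,\{2\}^i)$ and $\zeta_\Phi(\{2\}^{i+1},1,\{2\}^j)$ are equal to
$$2\sum_{r=1}^{i+j+1}(-1)^r\left[\binom{2r}{2i+2}-(1-2^{-2r})\binom{2r}{2j+1}\right]\zeta_\Phi(2r+1)\,\zeta_\Phi(\{2\}^{i+j+1-r}).$$
\end{corollary}

The algebra defined by the regularized double shuffle relations is a polynomial ring \cite{Ra}, hence is reduced. So (b) is a formal consequence of these relations.

\begin{remark}
For real multiple zeta values, (b) is Zagier's theorem \cite{Za}, the analytic input of \cite{Br}. Terasoma \cite{Te} proved it for associators. We know of no earlier derivation from the double shuffle relations. The closest result we know in this direction is Li's derivation of the Ohno--Zagier relation \cite{Li2}, which corresponds to Gauss's formula for ${}_2F_1(1)$.
\end{remark}

Our last result concerns matrices of any size. Let $\kk$ be algebraically closed, and let $a,b\in M_N(\kk)$ be such that $a$, $b$, $a+b$ are diagonalizable. The pair $(a,b)$ is {\em rigid} if the squares of the multiplicities of the eigenvalues of these three matrices add up to $N^2+2$. Denote their distinct eigenvalues by $\alpha_i$, $\beta_j$, $\gamma_l$. The pair is {\em generic} if every rational relation
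$$\sum n_i\alpha_i+\sum n'_j\beta_j=\sum n''_l\gamma_l,\qquad\text{with }\sum n_i=\sum n'_j=\sum n''_l,$$
is a multiple of the relation $\tr a+\tr b=\tr(a+b)$.

\begin{theorem}\label{rigid}
Let $(a,b)$ be rigid and generic. Let $e$ be an eigenvector of $a$ and $e^*$ a left eigenvector of $b$, both for simple eigenvalues. There are integral linear combinations $\ell_1,\ldots,\ell_m,\ell'_1,\ldots,\ell'_m$ of the eigenvalues of $a,b,a+b$ such that, for every $\Phi\in\DMR(\kk)$,
$$e^*\Phi(ha,hb)e=(e^*e)\prod_{i=1}^m\frac{\Gamma_\Phi(h\ell_i)}{\Gamma_\Phi(h\ell'_i)}.$$
\end{theorem}

The proof computes the $\ell_i,\ell_i'$. For the KZ associator, this is a form of Oshima's connection formula \cite{Os}.

\begin{remark}
We view the harmonic coproduct as a multiplicative convolution, an idea due to Deligne and Terasoma. Lemmas \ref{thomae} and \ref{dixon} below are algebraic substitutes for the classical theorems of Thomae and Dixon on ${}_3F_2(1)$. Li's analytic proof of Zagier's formula \cite{Li1} also goes through ${}_3F_2$ identities. The proof of Theorem \ref{rigid} follows Katz's algorithm \cite{Ka}, in the additive form of \cite{DR}, as Oshima's does.
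\end{remark}

\section{Proof of Theorem \ref{main}}

We may assume that $\kk$ is algebraically closed. We fix $\psi$ as in the theorem, and put $\delta=\delta_\psi$ and $K=\psi_BB\in W$. The derivation $\delta$ preserves $W$. The series
$$\TT(u)=\sum_{m\geq0}y_mu^{-m}=1-(u-A)^{-1}B$$
satisfies $\Delta_*\TT=\TT\otimes\TT$.

A series $T\in1+u^{-1}M_r(\kk)[[u^{-1}]]$ determines an algebra morphism $W\to M_r(\kk)$, $w\mapsto w(T)$, which takes $\TT$ to $T$. We write $\delta T$ for the image of $\delta\TT$. The letter $\tau$ always denotes such a series with $r=1$, which we call a scalar series. Then $w(\tau T)$ is the value of $\Delta_*(w)$ at $(\tau,T)$.

Apart from $\psi\in\f_2$, the following proposition is the only property of $\psi$ that we use.

\begin{proposition}\label{scalar}
For all $\tau$ and $T$, one has $K(\tau T)=K(T)$ and $\delta(\tau T)=\tau\,\delta T$. In particular, $K(\tau)=0$ and $\delta\tau=0$.
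\end{proposition}

\begin{proof}[Proof for $\psi\in\dmr_0(\kk)$]
As $c(\psi)=0$, the element $K$ is primitive. By \cite[Proposition 4.3.1]{Ra}, the endomorphism $w\mapsto wK+\delta(w)$ of $W\simeq F_2/F_2A$ induced by $s_\psi$ is a coderivation of $\Delta_*$. Hence $\delta$ is a coderivation, and
$$K(\tau T)=K(\tau)+K(T),\qquad\delta(\tau T)=(\delta\tau)T+\tau\,\delta T.$$
So $K(\tau)$ and the coefficients of $\delta\tau/\tau$ are additive polynomial functions of $\tau$. Such a function is linear in the coefficients of $\log\tau$, so it vanishes as soon as its terms linear in the $y_m$ vanish. Now $(K|y_n)=-c(\psi)=0$, and each word of $\delta(y_m)$ contains $B$ at least twice. Therefore $K(\tau)=0$ and $\delta\tau=0$.
\end{proof}

\begin{proof}[Proof for $\psi\in\krv_2(\kk)$]
Put $H=\tr(A\psi_1+B\psi_2)/(n+1)$. By the first equation of (\ref{KV}), $\psi_1$ and $\psi_2$ are the cyclic derivatives of $H$ with respect to $A$ and $B$. Each word of $H$ contains $B$, so $H$ is a combination of cyclic words in the $y_m$. Taking traces, it defines a function $H(T)$.

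We first show that $H(\tau T)=H(T)$. Deleting a letter $A$ from $H$ in all possible ways gives $\tr\psi_1=0$. Hence $H(T(u+x))=H(T(u))$ for $x\in\kk$. The derivative of $H$ along $T\mapsto(1+\eps u^{-1})T$ is obtained by applying the derivation $y_m\mapsto y_{m-1}$. On a cyclic word, this derivation deletes one $A$ from each maximal run of $A$'s, and deletes, with a minus sign, each $B$ which follows a $B$. So it is the sum of all deletions of a letter $A$, minus the sum of all contractions $AA\mapsto A$ and $BB\mapsto B$. Its value on $H$ is therefore
$$\tr\psi_1-\tr\big((\psi_1)_AA+(\psi_2)_BB\big),$$
which is zero since $\kappa=0$. By translation, the derivative of $H$ along $T\mapsto(1+\eps(u-x)^{-1})T$ vanishes for every $x$. Expanding in $x$, we obtain $H(\tau T)=H(T)$.

Let $H_m\in W$ be the cyclic derivative of $H$ with respect to $y_m$, and put $\nabla=\sum_mH_mu^{m-1}$. Denote by $(\ )_+$ the polynomial part of a Laurent series in $u^{-1}$, and by $(\ )_-$ the remaining part. Set
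$$L=\sum_jL_ju^j=(\TT\nabla)_+,\qquad R=\sum_jR_ju^j=(\nabla\TT)_+.$$
Differentiating $H(\tau T)=H(T)$ in $T$ gives $(\tau\nabla(\tau T))_+=\nabla(T)$. Hence $L(\tau T)=L(T)$ and $R(\tau T)=R(T)$. It remains to prove that
\begin{equation}\label{lax}
K=-L_0,\qquad\delta\TT=\TT R-L\TT.
\end{equation}
The cyclic derivatives of $H$ are
$$\psi_2=-\sum_mH_mA^{m-1},\qquad\psi_1=\sum_m\sum_{i=1}^{m-1}y_iH_mA^{m-1-i}.$$
So $\psi=-\sum_jL_jA^j$, and $K=-L_0$. Using $\sum_m[y_m,H_m]=0$, we get
$$\psi B=\sum_m\sum_{i=0}^{m-1}y_iH_my_{m-i}=\sum_m\sum_{i=1}^my_iH_my_{m-i}=\sum_jy_{j+1}R_j.$$
Finally $A^j(\TT-1)=(u-A)^{-1}y_{j+1}=(u^j\TT)_-$, so
$$\delta\TT=\psi(\TT-1)+(u-A)^{-1}\psi B=(\TT R-L\TT)_-.$$
As $(\TT R)_+=(\TT\nabla\TT)_+=(L\TT)_+$, this proves (\ref{lax}).
\end{proof}

A {\em realization} of $T$ is a triple $(a,p,q)$, where $a$ is an endomorphism of a finite-dimensional space $V$, $p:\kk^r\to V$ and $q:V\to\kk^r$ are linear, and
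$$T=1-q(u-a)^{-1}p.$$
We then put $b=pq$. For $f\in F_2$ one has $(fB)(T)=qf(a,b)p$. It follows that
\begin{gather}
q\psi(a,b)e=K(T)qe\quad\text{if }e\in V\text{ and }ae=0,\label{Kf}\\
\delta T=q(u-a)^{-1}\psi(a,b)p-q\psi(a,b)(u-a)^{-1}p.\label{df}
\end{gather}

Let $\tau=\prod_i(u-z_i)/(u-\pi_i)$ have $d$ distinct poles, none of which is among the $z_i$. Let $E_\tau$ be the space of rational functions which vanish at $\infty$ and have at most simple poles at the $\pi_i$ and no other poles. Partial fractions give a {\em minimal} realization of $\tau$: the matrix $a$ is $\operatorname{diag}(\pi_1,\ldots,\pi_d)$, and all entries of $p$ and $q$ are nonzero. The eigenvalues of $a+b$ are the $z_i$, and $qp=\sum z_i-\sum\pi_i$. The pair $(a,b)$ is irreducible. The maps $v\mapsto q(u-a)^{-1}v$ and $w\mapsto w(u-a)^{-1}p$ identify $V$ and $V^*$ with $E_\tau$.

\begin{lemma}\label{small}
For a minimal realization of $\tau$, one has $q\psi(a,b)=0$ and $\psi(a,b)p=0$. If $d\leq2$ and $qp\neq0$, then $\psi(a,b)=0$. Moreover, $\psi_B$ vanishes on commuting scalars.
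\end{lemma}

\begin{proof}
As $\psi$ is a Lie element of degree $>1$, we have $\psi(a,b)=\psi(a-\pi_i,b)$. The triple $(a-\pi_i,p,q)$ realizes the scalar series $\tau(u+\pi_i)$. So (\ref{Kf}) and Proposition \ref{scalar} show that $q\psi(a,b)$ kills each eigenvector of $a$. Then $\delta\tau=0$ and (\ref{df}) give $\psi(a,b)p=0$.

If $d\leq2$ and $qp\neq0$, then $V=\kk p\oplus\ker q$ with $\dim\ker q\leq1$. The endomorphism $\psi(a,b)$ kills $p$, takes values in $\ker q$ and is traceless, so it is zero. For $d=1$, the equality $K(\tau)=0$ reads $b\,\psi_B(a,b)=0$, which gives the last claim.
\end{proof}

After subtracting from $b$ one of its eigenvalues, a general pair of $2\times2$ matrices comes from a minimal realization with $qp\neq0$. So $\psi$ vanishes on all pairs of $2\times2$ matrices, which is the first half of (a).

Since $\delta\tau=0$, we may define a linear operator $\Omega_\tau$ on $u^{-1}\kk[[u^{-1}]]$ by
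$$\delta\mat{\tau}{o}{0}{1}=\mat{0}{\Omega_\tau(o)}{0}{0}.$$

\begin{lemma}\label{trace}
The operator $\Omega_\tau$ preserves $E_\tau$, is traceless on it, and kills $\tau-1$.
\end{lemma}

\begin{proof}
Let $(a,p,q)$ be a minimal realization of $\tau$, and put $o_v=-q(u-a)^{-1}v$ for $v\in V$. The triple $\big(a,(p\ \,v),\binom q0\big)$ realizes $\left(\begin{smallmatrix}\tau&o_v\\0&1\end{smallmatrix}\right)$, with the same $b=pq$. By (\ref{df}) and Lemma \ref{small}, $\Omega_\tau(o_v)=-o_{\psi(a,b)v}$. The claims follow, since $\psi(a,b)$ is traceless and kills $p$, and $o_p=\tau-1$.
\end{proof}

We say that $\tau$ is {\em null} if $\Omega_\tau$ induces the zero map on $E_\tau/\kk(\tau-1)$.

We now compute $\Omega_\tau$ from a factorization $\tau=\tau_1/\tau_2$. Let $(a_i,p_i,q_i)$, $i=1,2$, be minimal realizations of $\tau_i$ on spaces $V_i$, with $\dim V_i\leq2$ and $q_ip_i\neq0$. On $X=\Hom(V_2,V_1)$, define
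$$a_X(\eta)=a_1\eta-\eta a_2,\qquad b_X(\eta)=b_1\eta-\eta b_2.$$
For $v\in V_1$ and $w\in V_2^*$, put
$$\beta_{v,w}=vq_2+p_1w\in X,\qquad o_{v,w}=-q_1(u-a_1)^{-1}v-w(u-a_2)^{-1}p_2.$$
Then
\begin{equation}\label{block}
T=\mat{\tau_1}{o_{v,w}}{0}{\tau_2}\quad\text{is realized by}\quad
\tilde a=\mat{a_1}00{a_2},\ \ \tilde p=\mat{p_1}v0{p_2},\ \ \tilde q=\mat{q_1}w0{q_2},
\end{equation}
and $\tilde b=\left(\begin{smallmatrix}b_1&\beta_{v,w}\\0&b_2\end{smallmatrix}\right)$.

\begin{lemma}\label{two}
Put $\eta=\psi_B(a_X,b_X)\beta_{v,w}$. Then $\psi(\tilde a,\tilde b)=\left(\begin{smallmatrix}0&\eta\\0&0\end{smallmatrix}\right)$, and
$$\Omega_{\tau_1/\tau_2}(o_{v,w}/\tau_2)=o_{v',w'}/\tau_2,\qquad\text{where }v'=-\eta p_2,\ w'=q_1\eta.$$
Moreover, $\beta_{v',w'}=b_X(\eta)$.
\end{lemma}

\begin{proof}
The diagonal blocks of $\psi(\tilde a,\tilde b)$ vanish by Lemma \ref{small}. As $\psi$ is a Lie element, the remaining block can be computed in the Lie algebra $(\mathfrak{gl}(V_1)\oplus\mathfrak{gl}(V_2))\ltimes X$. This Lie algebra acts on $X\oplus\kk$ by affine transformations, and evaluating $\psi=\psi_AA+\psi_BB$ on $(0,1)$ gives $\eta$.

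By (\ref{df}), the upper right entry of $\delta T$ is
$$q_1(u-a_1)^{-1}\eta p_2-q_1\eta(u-a_2)^{-1}p_2=o_{v',w'}.$$
Now use $\delta(T/\tau_2)=(\delta T)/\tau_2$. The last formula is immediate.
\end{proof}

\begin{lemma}\label{thomae}
Let $\tau=\prod_{i=0}^2(u-z_i)/(u-\pi_i)$, where the six numbers $z_i,\pi_i$ are distinct, and assume that $\lambda=\sum z_i-\sum\pi_i$ differs from $0$ and from $z_0-\pi_0$. Let $(a,b)$ be an irreducible pair of $2\times2$ matrices with spectra
$$a:\ \{\pi_1-z_0,\ \pi_2-z_0\},\qquad b:\ \{z_0-\pi_0,\ \lambda\},\qquad a+b:\ \{z_1-\pi_0,\ z_2-\pi_0\}.$$
Such a pair exists, and $\tau$ is null if and only if $\psi_B(a,b)=0$.
\end{lemma}

\begin{proof}
Take
$$\tau_1=\frac{(u-z_1)(u-z_2)}{(u-\pi_1)(u-\pi_2)},\qquad\tau_2=\frac{u-\pi_0}{u-z_0}.$$
Then $(a_X,b_X)$ is irreducible and has the given spectra. An irreducible pair of $2\times2$ matrices is determined up to conjugation by these spectra, so we may assume $(a,b)=(a_X,b_X)$.

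The map $(v,w)\mapsto o_{v,w}/\tau_2$ is an isomorphism $V_1\oplus V_2^*\to E_\tau$, and it takes $(p_1,-q_2)$ to $\tau-1$. The map $(v,w)\mapsto\beta_{v,w}$ is onto $X$, with kernel spanned by $(p_1,-q_2)$. This identifies $E_\tau/\kk(\tau-1)$ with $X$. By Lemma \ref{two}, $\Omega_\tau$ then corresponds to $b_X\psi_B(a_X,b_X)$. Since $b_X$ is invertible, the lemma follows.
\end{proof}

From now on, $(x_0,x_1,x_2)\in\kk^3$ lies outside a finite union of hyperplanes.

\begin{lemma}\label{dixon}
The function $\tau=\prod_{i=0}^2(u+x_i)/(u-x_i)$ is null.
\end{lemma}

\begin{proof}
We have $\tau=\tau_1/\tau_2$ with
$$\tau_1(u)=\frac{u(u+x_0)}{(u-x_1)(u-x_2)},\qquad\tau_2(u)=\tau_1(-u).$$
If $(a,p,q)$ is a minimal realization of $\tau_1$, then $(-a^t,-q^t,p^t)$ is one of $\tau_2$. With these choices $X=M_2(\kk)$, and
$$a_X(\eta)=a\eta+\eta a^t,\qquad b_X(\eta)=b\eta+\eta b^t.$$
These operators preserve symmetric and antisymmetric matrices. On the line of antisymmetric matrices they are scalars, so $\psi_B(a_X,b_X)$ vanishes there by Lemma \ref{small}.

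Let $\eps=\pm1$ and take $w=\eps v^t$. Then
$$\beta_{v,w}=vp^t+\eps pv^t,\qquad o_{v,w}=-g(u)-\eps g(-u),\qquad\text{where }g(u)=q(u-a)^{-1}v.$$
As $v$ varies, $o_{v,w}$ runs over the functions $P(u)/\big((u^2-x_1^2)(u^2-x_2^2)\big)$ with $\deg P\leq3$ and $P(-u)=\eps P(u)$. If $D=\prod_i(u-x_i)$, then $o_{v,w}/\tau_2=P/(uD)$.

We apply Lemma \ref{two}. For $\eps=-1$ we have $\eta=0$. Taking $P=u$ and $P=u^3$, we get
$$\Omega_\tau(1/D)=\Omega_\tau(u^2/D)=0.$$
For $\eps=1$, the matrix $\eta$ is symmetric, so $v'=\eta q^t$ and $w'=q\eta=v'^t$. Taking $P=u^2$, we get $\Omega_\tau(u/D)=P'/(uD)$, with $P'$ even of degree $\leq2$. By Lemma \ref{trace} this function lies in $E_\tau$, so $P'=\mu u^2$ for some $\mu\in\kk$.

Thus the matrix of $\Omega_\tau$ in the basis $1/D,\ u/D,\ u^2/D$ of $E_\tau$ is $\operatorname{diag}(0,\mu,0)$. Its trace is zero by Lemma \ref{trace}, so $\mu=0$.
\end{proof}

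\begin{proof}[End of proof of Theorem \ref{main} (a)]
Put $x=x_0+x_1+x_2$. Apply Lemma \ref{thomae} to the null function of Lemma \ref{dixon}, with $\pi_0=x_0$ and $z_0=-x_1$. We find that $\psi_B$ vanishes on the irreducible pair with spectra
$$a:\ \{2x_1,\ x_1+x_2\},\qquad b:\ \{-x_0-x_1,\ -2x\},\qquad a+b:\ \{-2x_0,\ -x_0-x_2\}.$$
Lemma \ref{thomae} attaches the same spectra to
$$\tau'=\frac{u\,(u-2x_1-2x_2)(u-x-x_1)}{(u-2x)(u-2x_1)(u-x_1-x_2)}$$
with $\pi_0=2x$ and $z_0=0$. So $\tau'$ is null.

Apply Lemma \ref{thomae} to $\tau'$ again, this time with $\pi_0=x_1+x_2$ and $z_0=x+x_1$. We find that $\psi_B$ vanishes on the irreducible pair with spectra
$$a:\ \pm(x_0+x_2),\qquad b:\ \pm(x_0+x_1),\qquad a+b:\ \pm(x_1+x_2).$$
The conjugates of these pairs are Zariski dense in $\SL_2(\kk)^2$. This proves (a).
\end{proof}

\begin{proposition}\label{hoffman}
One has $K(T)=0$ and $\delta T=0$ for every series of the form
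$$T=\mat{1+\mu u^{-2}}{\nu_1u^{-1}+\nu_2u^{-2}+\nu_3u^{-3}}{0}{1+\mu'u^{-2}}.$$
\end{proposition}

\begin{proof}
For general $\rho,s,t\in\kk$, take
$$\tau_1=\frac{(u-\rho)^2-s^2}{u^2-t^2},\qquad\tau_2=\frac{u-\rho}{u}.$$
Here $a_2=0$, $b_2=\rho$, $\tr a_1=0$ and $\tr b_1=2\rho$. So $a_X$ and $b_X$ are traceless $2\times2$ matrices. By (a) and Lemma \ref{two}, $\psi(\tilde a,\tilde b)=0$ for all $v,w$.

Let $T$ be as in (\ref{block}). Then $\delta T=0$ by (\ref{df}). The matrix $K(T)$ is strictly upper triangular by Proposition \ref{scalar}. By (\ref{Kf}), applied to a nonzero $e\in V_2$, it kills the vector $\tilde qe$, whose second entry is nonzero. So $K(T)=0$.

As $v,w$ vary, $o_{v,w}$ runs over all the $Q(u)/\big(u(u^2-t^2)\big)$ with $\deg Q\leq2$. The identities $K(T)=0$ and $\delta T=0$ are polynomial in $\rho,s,t$ and $Q$, so they hold for all values of these parameters. Set $\rho=0$ and multiply $T$ by the scalar series $1-t^2u^{-2}$. By Proposition \ref{scalar}, the identities hold for
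$$\mat{1-s^2u^{-2}}{Q(u)u^{-3}}{0}{1-t^2u^{-2}},$$
which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (b)]
The upper right entry of $K(T)$ in Proposition \ref{hoffman} is
$$\sum_{i,j\geq0}\sum_{k=1}^3(K|y_2^iy_ky_2^j)\,\mu^i\nu_k\mu'^j.$$
So $\psi$ has coefficient zero on the words $(AB)^iA^{k-1}B(AB)^j$, $k=1,2,3$. The only other nonempty words of block degree $\leq1$ are the $(AB)^mA$. The shuffle product of $A$ and $(AB)^m$ is
$$(AB)^mA+2\sum_{i+j=m-1}(AB)^iA^2B(AB)^j,$$
and it is orthogonal to the Lie element $\psi$. So $(\psi|(AB)^mA)=0$.
\end{proof}

\section{Proofs of Corollaries \ref{free} and \ref{zagier}}

\begin{proof}[Proof of Corollary \ref{free}]
We use the following result of Keilthy \cite{Ke}, which rests on \cite{Br}. The decreasing filtration by block degree is compatible with the Ihara bracket, and the block degree one parts of the motivic generators $\sigma_n$ generate a free Lie subalgebra of the associated graded.

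The $\sigma_n$ lie in $\dmr_0(\kk)$ and in $\krv_2(\kk)$. Rescale $\psi_n$ so that $c(\psi_n)=c(\sigma_n)$. By Theorem \ref{main} (b), $\psi_n$ and $\sigma_n$ have the same block degree one part. They have no block degree zero part, since $n$ is odd.

Let $P$ be a nonzero Lie polynomial, and let $P_r$ be its nonzero component of smallest length $r$. The block degree $r$ part of $P(\psi_3,\psi_5,\ldots)$ is that of $P_r(\sigma_3,\sigma_5,\ldots)$, which is nonzero.
\end{proof}

\begin{proposition}\label{same}
Let $\Phi,\Phi'\in\DMR(\kk)$ satisfy $\Gamma_\Phi=\Gamma_{\Phi'}$. Then $\Phi_B(ha,hb)=\Phi'_B(ha,hb)$ for $a,b\in\SL_2(\kk)$, and $\zeta_\Phi$, $\zeta_{\Phi'}$ agree on the indices $(\{2\}^i,k,\{2\}^j)$, $k=1,2,3$.
\end{proposition}

\begin{proof}
By \cite[Th\'eor\`eme I]{Ra}, two elements of $\DMR(\kk)$ with the same $\zeta(2)$ are related by $\Phi=\exp(s_\psi)\Phi'$, where $\psi=\sum_{n\geq3}\psi_n$ lies in the degree completion of $\dmr_0(\kk)$. The coefficients of $A^{n-1}B$ give $\zeta_\Phi(n)=\zeta_{\Phi'}(n)-c(\psi_n)$. So $c(\psi_n)=0$ for all $n$, and the results of Section 1 apply to each $\psi_n$.

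For $a,b\in\SL_2(\kk)$ and $v\in\kk^2$, consider the $3\times3$ matrices
$$\hat a=\mat a000,\qquad\hat b=\mat bv00.$$
By Theorem \ref{main} (a), each $\psi_n$ vanishes on $(\hat a,\hat b)$. Then so does $s_{\psi_n}(f)$ for every $f\in F_2$. Hence $\Phi(h\hat a,h\hat b)=\Phi'(h\hat a,h\hat b)$. The upper right blocks give the first claim.

Let $\operatorname{pr}:F_2\to W$ be the projection along $F_2A$. The operator $s_{\psi_n}$ preserves $F_2A$, so
$$\operatorname{pr}(s_{\psi_n}f)=\operatorname{pr}(f)\,(\psi_n)_BB+\delta_{\psi_n}(\operatorname{pr}f).$$
By Proposition \ref{hoffman}, this element vanishes at every $T$ of the form given there. So in each degree, $1+\Phi_BB$ and $1+\Phi'_BB$ take the same values at these $T$. The upper right entries give the second claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{zagier}]
Part (a) is contained in Proposition \ref{same}.

For (b), let $\mathcal H$ be the algebra of motivic multiple zeta values. It is a polynomial $\QQ$-algebra, and $\zeta^{\mathfrak m}(2),\zeta^{\mathfrak m}(3),\zeta^{\mathfrak m}(5),\ldots$ are part of a system of generators \cite{Br}. Choose a morphism $\mathcal H\to\kk$ taking these elements to $\zeta_\Phi(2),\zeta_\Phi(3),\zeta_\Phi(5),\ldots$, and let $\Phi'$ be the image of the motivic KZ series. Motivic multiple zeta values satisfy the associator relations, hence duality and the regularized double shuffle relations \cite{Fu}. So $\Phi'\in\DMR(\kk)$.

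In $\DMR(\kk)$, the value $\zeta(2m)$ is a universal rational multiple of $\zeta(2)^m$, so $\Gamma_{\Phi'}=\Gamma_\Phi$. By Brown's motivic lift of Zagier's formula \cite[Theorem 4.3]{Br} and by duality, (b) holds for $\Phi'$. By Proposition \ref{same}, each term of (b) takes the same value for $\Phi$ and $\Phi'$.
\end{proof}

\section{Proof of Theorem \ref{rigid}}

We keep the notation $w(T)$ and the realizations of Section 1. We write $\Gamma(x)$ for $\Gamma_\Phi(hx)$, and $\Phi_*(T)\in M_r(\kk)[[h]]$ for the value of $\Phi_*$ at $T(u/h)$.

As $\Phi_*$ is group-like, $\Phi_*(\tau T)=\Phi_*(\tau)\Phi_*(T)$. In particular, $\log\Phi_*(\tau)$ is linear in the coefficients of $\log\tau$. It is therefore determined by the values $(\Phi_*|y_n)=\zeta_\Phi(n)$, and we obtain
\begin{equation}\label{mult}
\Phi_*\Big(\frac{u-\xi}{u-\gamma}\,T\Big)=\frac{\Gamma(\xi)}{\Gamma(\gamma)}\,\Phi_*(T).
\end{equation}

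A rigid generic pair is irreducible. Indeed, an invariant subspace gives a trace relation, which must be a multiple of the full one. But the multiplicities are coprime, since the square of their greatest common divisor divides $2$.

We argue by induction on $N$. If $N=1$, then $\Phi(ha,hb)=1$. Assume $N\geq2$, and let $\alpha,\beta$ be the eigenvalues of $e,e^*$. As $\alpha,\beta$ are simple, we may choose eigenvalues $\xi\neq\alpha$ of $a$, $\eta\neq\beta$ of $b$, and $\gamma$ of $a+b$, each of maximal multiplicity. Call these multiplicities $m_1,m_2,m_3$. Rigidity gives $N^2+2\leq N(m_1+m_2+m_3)$, so
$$d=m_1+m_2+m_3-N>0.$$
Adding scalars to $a$ and $b$ does not change $\Phi(ha,hb)$, so we may assume $\alpha=\eta=0$.

Write $b=pq$, where $p:\kk^r\to\kk^N$ is injective, $q$ is surjective and $r=N-m_2$. Put
$$T=1-q(u-a)^{-1}p,\qquad\text{so that}\qquad T^{-1}=1+q(u-a-b)^{-1}p.$$
By irreducibility, the residue of $T$ (resp., of $T^{-1}$) at an eigenvalue of $a$ (resp., of $a+b$) has rank equal to the multiplicity of this eigenvalue. By genericity, $a$ and $a+b$ have no common eigenvalue. Hence $T(\gamma)$ has rank $r-m_3$, and $T^{-1}(\xi)$ has rank $r-m_1$.

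Now put
$$T'=\frac{u-\xi}{u-\gamma}\,T,$$
let $(a',p',q')$ be a realization of $T'$ of smallest dimension $N'$, and put $b'=p'q'$. The poles of $T'$ and $T'^{-1}$ are simple. So $a'$ and $a'+b'$ are diagonalizable, with multiplicities given by the ranks of the residues. Also $q'p'=qp+\xi-\gamma$ is diagonalizable, and it is invertible by genericity. So $b'$ is diagonalizable, and the spectra change as follows.
\begin{itemize}
\item In $a'$, the eigenvalue $\xi$ is replaced by $\gamma$, with multiplicity $m_1-d$. Thus $N'=N-d$.
\item In $a'+b'$, the eigenvalue $\gamma$ is replaced by $\xi$, with multiplicity $m_3-d$.
\item In $b'$, the nonzero eigenvalues of $b$ are shifted by $\xi-\gamma$, and $0$ has multiplicity $m_2-d$.
\end{itemize}
The sum of the squares of the multiplicities changes by $d^2-2dN=N'^2-N^2$, so $(a',b')$ is rigid. The substitution on the nonzero eigenvalues is linear and invertible over $\QQ$, so $(a',b')$ is generic. The eigenvalues $0$ of $a'$ and $\beta'=\beta+\xi-\gamma$ of $b'$ are simple.

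We have $e^*=e_0^*q$, where $e_0^*$ is a left eigenvector of $qp$ for $\beta$. The vector $e_0=qe$ spans the image of the residue of $T$ at $0$. Since $ae=0$, we get
\begin{equation}\label{conn}
e^*\Phi(ha,hb)e=\Gamma(\beta)^{-1}\,e_0^*\Phi_*(T)e_0,\qquad e^*e=e_0^*e_0.
\end{equation}
The residue of $T'$ at $0$ is a nonzero multiple of that of $T$, and $e_0^*$ is a left eigenvector of $q'p'$ for $\beta'$. So we may choose $e'\in\ker a'$ with $q'e'=e_0$, and $e'^*=e_0^*q'$ is a left eigenvector of $b'$ for $\beta'$. Then $e'^*e'=e^*e$. Comparing (\ref{conn}) for the two pairs by means of (\ref{mult}), we find
$$e^*\Phi(ha,hb)e=\frac{\Gamma(\beta')\,\Gamma(\gamma)}{\Gamma(\beta)\,\Gamma(\xi)}\;e'^*\Phi(ha',hb')e'.$$
As $N'<N$, the induction hypothesis applies to $(a',b')$. None of the choices depends on $\Phi$, and the theorem follows. \qed

\end{document}
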